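\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumitem,geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TT}{\mathrm{TT}}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}
\title[Compactness for the constant $Q/R$-curvature equation]{Sharp dimension and regularity thresholds for compactness of the constant $Q/R$-curvature equation}
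\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^n,g_0)$ be a closed manifold which is not conformally equivalent to the round sphere. We prove that the conformal metrics with positive scalar curvature and a fixed positive constant quotient $Q/R$ form a compact set if $5\le n\le 25$ and $g_0\in C^{m,\alpha}$ with $m\ge4$ and $m+\alpha>\frac{n-4}{2}$. For every $n\ge13$ we construct a metric with $m+\alpha=\frac{n-4}2$ for which compactness fails. Together with the smooth examples of Li, Wang and Wei for $n\ge26$, this determines all dimensions $n\ge5$ and all such H\"older classes in which compactness holds. In dimension $25$, blow-up occurs for a metric of class $C^{10,1/2}$ and in no better H\"older class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g_0)$ be a closed connected Riemannian manifold. Once a conformally invariant curvature equation on $M$ is known to be solvable, one wants to know whether its solutions form a compact set. The round sphere must be excluded, since its conformal group is not compact. For the Yamabe equation, Schoen \cite{Schoen91} proposed to combine a Pohozaev identity with the positive mass theorem. After work of many authors, Khuri--Marques--Schoen \cite{KMS} carried out this program for $n\le24$. Brendle \cite{Brendle08} and Brendle--Marques \cite{BM} found smooth counterexamples for $n\ge25$. Counterexamples of finite regularity go back to Ambrosetti--Malchiodi \cite{AM} and Berti--Malchiodi \cite{BeM}.

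The constant $Q$-curvature equation has the same critical dimension. J.~Wei--Zhao \cite{WZ} proved non-compactness for $n\ge25$. Under natural positivity assumptions, compactness was proved by Li--Xiong \cite{LX} for $5\le n\le9$ and by Gong--Kim--J.~Wei \cite{GKW1} for $5\le n\le24$. The latter authors have recently found the critical dimensions for the $Q$-curvatures of all orders \cite{GKW2,GKW3}.

This paper concerns the Yamabe problem for the quotient $Q/R$, which was introduced by Ge--Wang--Wei \cite{GWW} and solved by them when $R_{g_0}\ge0$ and $Q_{g_0}$ is semi-positive. Let $n\ge5$. The metric $g_u=u^{\frac4{n-4}}g_0$ satisfies $Q_{g_u}=\frac{n^2-4}{8(n-1)}R_{g_u}$ if and only if
\begin{equation}\label{eq}
P_{g_0}u=\frac{(n+2)(n-4)}4\,u^{\frac2{n-4}}L_{g_0}u^{\frac{n-2}{n-4}},\qquad u>0,
\end{equation}
where $P_{g_0}$ is the Paneitz operator and $L_{g_0}=-\Delta_{g_0}+\frac{n-2}{4(n-1)}R_{g_0}$. Any other positive value of $Q/R$ reduces to this one by scaling. We put
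\[
\cM(g_0)=\{u\in C^4(M): u\text{ solves \eqref{eq} and }R_{g_u}>0\}.
\]
The associated functional is
\[
\mathcal I_{4,2}(M,g)=\frac{\frac{n-4}2\int_MQ_g\,dv_g}{\big(\int_MR_g\,dv_g\big)^{\frac{n-4}{n-2}}},
\]
and $Y_{4,2}(\Sp^n)$ denotes its value at the round sphere.

Li--Wang--Wei \cite[Theorem 1.1]{LWW} constructed, for each $n\ge25$, a metric $g_0$ on $\Sp^n$ which is not conformally flat and for which $\cM(g_0)$ is unbounded. Their metric is smooth if $n\ge26$, and of class $C^9$ but not $C^{10}$ if $n=25$. Lu \cite{Lu} then classified the entire solutions with nonnegative scalar curvature. To our knowledge, no general compactness theorem for \eqref{eq} was known in any dimension. We prove compactness in every dimension $n\ge5$ not covered by the smooth examples.

\begin{thm}\label{thm:compact}
Let $5\le n\le25$. Let $m\ge4$ be an integer and $0<\alpha\le1$, with $m+\alpha>\frac{n-4}2$. Suppose that $g_0$ is a $C^{m,\alpha}$ metric on a closed connected manifold $M^n$, and that $(M,g_0)$ is not conformally equivalent to the round sphere. Then there is a constant $C$ such that
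\[
C^{-1}\le u\le C\qquad\text{for all }u\in\cM(g_0),
\]
and $\cM(g_0)$ is compact in $C^4(M)$.
\end{thm}

There is no hypothesis on the energy of the solutions, on a Green function, or on a mass. Our second theorem shows that the bound on $m+\alpha$ is optimal. Note that this bound is automatic for $n\le12$.

\begin{thm}\label{thm:blowup}
Let $n\ge13$, and write $\frac{n-4}2=m+\alpha$ with $m\in\mathbb N$ and $\alpha\in\{\frac12,1\}$. There are a metric $g_0\in C^{m,\alpha}$ on $\Sp^n$, smooth away from one point, and a sequence $u_j\in\cM(g_0)$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $g_0$ is not conformally flat,
\item $\mathcal I_{4,2}(\Sp^n,g_{u_j})<Y_{4,2}(\Sp^n)$ for all $j$, and $\mathcal I_{4,2}(\Sp^n,g_{u_j})\to Y_{4,2}(\Sp^n)$,
\item $\sup_{\Sp^n}u_j\to\infty$.
\end{enumerate}
\end{thm}

The two theorems and the smooth examples of \cite{LWW} give the following classification.

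\begin{cor}\label{cor}
Let $n\ge5$, $m\ge4$ and $0<\alpha\le1$. The set $\cM(g_0)$ is compact for every closed connected $(M^n,g_0)$ of class $C^{m,\alpha}$ which is not conformally equivalent to the round sphere if and only if
\[
n\le25\qquad\text{and}\qquad m+\alpha>\frac{n-4}2 .
\]
For smooth metrics, the corresponding statement holds if and only if $n\le25$.
\end{cor}

\begin{rmk}[Dimension $25$]
It is asserted without proof in \cite[Remark 1.1]{LWW} that the Pohozaev form is coercive when $n=25$, and it is suggested there that the regularity $C^9$ may be optimal. Proposition \ref{prop:coercive} confirms the coercivity. The optimal regularity, however, is $C^{10,1/2}$. In particular, smooth blow-up examples exist in dimension $25$ for the equations $R=\mathrm{const}$ and $Q=\mathrm{const}$, but not for $Q/R=\mathrm{const}$.
\end{rmk}

We now describe the proofs and their sources. Theorem \ref{thm:compact} follows Schoen's program in that it plays a Pohozaev identity against a mass. We obtain the identity from diffeomorphism invariance, as in \cite{Schoen88}. We express its quadratic part by the Hessian of a Riemannian functional on transverse-traceless tensors, and split it into scalar, vector and tensor types. This point of view appears in Brendle \cite{Brendle07} and is developed for the $Q$-curvatures in \cite{GKW3}. The form for $Q/R$ is a \emph{difference} of the forms for $Q$ and for $R$, so its positivity does not follow from theirs in any dimension. We reduce it to a statement on zeros of Jacobi polynomials and to four explicit matrices of size at most five.

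The analytic part differs from \cite{KMS,LX,GKW1,GKW3}. We study only the highest bubble, on the largest ball where it approximates the solution; radii of this kind are used in \cite{Druet}. An $H^2$ estimate on this ball suffices, and we never need to show that blow-up points are isolated or simple. The boundary term of the Pohozaev identity is the flux of the gradient of the scalar curvature. In the limit it becomes the fourth-order energy of Avalos--Laurain--Lira \cite{ALL}. A local argument in the spirit of \cite{ALL,GM,HY} then shows that the limit metric is Ricci-flat, which excludes all other bubbles at once. The only result on \eqref{eq} which we quote in this proof is Lu's Liouville theorem.

Theorem \ref{thm:blowup} uses compactly supported perturbations, as in \cite{AM,BeM}, in place of the profiles of \cite{LWW}.

\medskip
\textit{Organization of the paper.}
Section \ref{sec:pre} contains local estimates. In Section \ref{sec:energy} we expand the energy at the round metric, and in Section \ref{sec:poho} we prove a Pohozaev-type inequality. Theorems \ref{thm:compact} and \ref{thm:blowup} are proved in Sections \ref{sec:compact} and \ref{sec:blowup}. The positivity of the Pohozaev form is verified in Appendix \ref{app}.

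\section{Preliminaries}\label{sec:pre}

\subsection{Local estimates}
Let $A_g$ be the Schouten tensor, $J_g=\frac{R_g}{2(n-1)}$ its trace and $\mathring A_g$ its trace-free part. Then
\begin{equation}\label{Q}
Q_g=-\Delta_gJ_g+\frac n2J_g^2-2|A_g|^2 .
\end{equation}
With $\kappa_n=\frac{n^2-4}{2n}$, equation \eqref{eq} says that $\cN(g_u)=0$, where
\begin{equation}\label{N}
\cN(g):=Q_g-\frac{n^2-4}4J_g=-\Delta_gJ_g+\kappa_nJ_g\Big(J_g-\frac n2\Big)-2|\mathring A_g|^2 .
\end{equation}
Evaluating \eqref{N} at a minimum point of $J_{g_u}>0$, we find
\begin{equation}\label{Jlower}
J_{g_u}\ge\frac n2\qquad\text{for all }u\in\cM(g_0).
\end{equation}

Fix $\gamma\in(0,\alpha)$.

\begin{lem}\label{lem:harnack}
Let $g_0$ be a metric on $B_2\subset\R^n$ with $g_0\ge K^{-1}|dx|^2$ and $\|g_0\|_{C^{4,\gamma}}\le K$. Let $u\in C^4(B_2)$ solve \eqref{eq}, with $R_{g_u}>0$ and $u\le K$. Then
\[
\|u\|_{C^{4,\gamma}(B_1)}\le C(n,\gamma,K)\inf_{B_1}u .
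\]
\end{lem}

\begin{proof}
Put $L'u=-\Delta_{g_0}u+\frac{n-4}2J_{g_0}u$. Equation \eqref{eq} reads
\begin{equation}\label{eq2}
P_{g_0}u=\frac{n^2-4}4\,u^{\frac4{n-4}}\Big(L'u-\frac2{n-4}\frac{|\nabla u|^2}u\Big),
\end{equation}
and the bracket is positive because $R_{g_u}>0$. Hence $L'u>0$, and the weak Harnack inequality gives $\|u\|_{L^1(B_{3/2})}\le C\inf_{B_{5/4}}u$. Moreover $P_{g_0}u=VL'u$ for a function $V$ with $0<V\le C$. The interior estimates for this linear equation bound $u/\inf_{B_{5/4}}u$ in $W^{4,p}(B_{5/4})$ for every $p<\infty$. The Schauder estimates for \eqref{eq2} complete the proof.
\end{proof}

\subsection{Entire solutions}
For $\xi\in\R^n$ and $\lambda>0$, set
\[
w_{\xi,\lambda}(x)=\frac{2\lambda}{\lambda^2+|x-\xi|^2},\qquad \bar g_{\xi,\lambda}=w_{\xi,\lambda}^2|dx|^2,\qquad \bar g_\lambda=\bar g_{0,\lambda}.
\]
These are round metrics of curvature one on $\Sp^n=\R^n\cup\{\infty\}$.

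\begin{thm}[{Lu \cite[Theorem 1.2]{Lu}}]\label{thm:Lu}
Let $n\ge5$, and let $u\in C^4(\R^n)$ be a positive solution of \eqref{eq} for the Euclidean metric, with $-\Delta u^{\frac{n-2}{n-4}}\ge0$. Then $u$ is constant or $u=w_{\xi,\lambda}^{(n-4)/2}$ for some $\xi$ and $\lambda$.
\end{thm}

\subsection{Local form of the background metric}\label{sec:coord}
Let $\cP$ be the space of symmetric matrices $H=\sum_{2\le k\le\frac{n-4}2}H_k$, with $H_k$ a homogeneous polynomial of degree $k$, such that
\[
\tr H=0,\qquad H(x)x=0 .
\]
Thus $\cP=\{0\}$ if $n\le7$. Let $g_0$ be as in Theorem \ref{thm:compact}. Put $d=\max\{1,\lfloor\frac{n-4}2\rfloor\}$, so that $d\le m$, and fix $s$ with
\[
\max\Big\{1,\frac{n-4}2\Big\}<s\le\min\{m+\alpha,d+1\}.
\]
Given $p\in M$, take the Taylor polynomial of $g_0$ of degree $d$ at $p$ in a fixed finite atlas. Use the conformal normal coordinates \cite[Section 5]{LP} of this smooth metric; the conformal factor in their construction is $1+O(|x|^2)$. In these coordinates
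\begin{equation}\label{coord}
g_0=e^{2\omega}e^h,\qquad \tr h=0,\qquad \omega(0)=0,\quad d\omega(0)=0,
\end{equation}
and the Taylor polynomial $H$ of $h$ of degree $d$ belongs to $\cP$. The charts are defined on a ball of fixed radius, and the charts, $\omega$ and $h$ obey $C^{m,\alpha}$ bounds independent of $p$. By Taylor's theorem,
\begin{equation}\label{taylor}
\|(h-H)(\rho\,\cdot)\|_{C^{4,\gamma}(B_1)}\le C\rho^s\qquad\text{for all small }\rho>0 .
\end{equation}

\section{Energy expansion}\label{sec:energy}

Consider the Riemannian functional
\[
\cE(g)=\int\Big(Q_g-\tfrac{(n+2)(n-4)}4J_g\Big)dv_g
=\int\Big(\kappa_nJ_g^2-2|\mathring A_g|^2-\tfrac{(n+2)(n-4)}4J_g\Big)dv_g .
\]
Under the variation $2\psi g$, the integrals of $Q$ and $J$ vary by $(n-4)\int Q\psi$ and $(n-2)\int J\psi$. Therefore
\begin{equation}\label{first}
d\cE_g(2\psi g)=(n-4)\int\cN(g)\psi\,dv_g .
\end{equation}
Let $\bar g$ be a round metric of curvature one on $\Sp^n$. By symmetry, the gradient of $\cE$ at $\bar g$ is a multiple of $\bar g$. It vanishes by \eqref{first}, so $\bar g$ is critical among all metrics.

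\subsection{The Hessian}
We identify symmetric two-tensors with endomorphisms by means of $\bar g$, and write $\|\cdot\|$ for the norm of $H^2(\Sp^n,\bar g)$. Let $\cK=\ker(\Delta_{\bar g}+n)$. For a function $f$, write $f=f^\parallel+f^\perp$ with $f^\parallel\in\cK$ and $f^\perp\perp\cK$ in $L^2$. Every symmetric two-tensor has a York decomposition \cite[Chapter 4]{Besse}
\[
S=S^{\TT}+\Lie_X\bar g+2\pi(S)\bar g,\qquad \pi(S)\perp\cK,
\]
where $S^{\TT}$ is trace-free and divergence-free (TT). The maps $S\mapsto S^\TT$ and $S\mapsto\pi(S)$ are bounded on $H^1$ and on $H^2$. Set
\[
D=\nabla^*\nabla+2,\qquad \beta=\frac{n(n+2)(n-2)^2}{16(n-1)},\qquad
\cA=\Big(-\Delta+\frac{n^2-4}4\Big)(-\Delta-n),
\]
and define a bounded symmetric form on $H^2$ by
\[
q(S,S')=\int_{\Sp^n}\langle D(D+\beta)S^\TT,S'^{\,\TT}\rangle\,dv_{\bar g}.
\]

\begin{lem}\label{lem:hessian}
We have
\[
d^2\cE_{\bar g}(S,S')=-\frac{q(S,S')}{(n-2)^2}+(n-4)\int_{\Sp^n}\pi(S)\,\cA\pi(S')\,dv_{\bar g}.
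\]
\end{lem}

\begin{proof}
Lie derivatives lie in the kernel of the Hessian. The linearization of $J$ is $(-\Delta-n)\psi$ in the direction $2\psi\bar g$, and zero in TT directions. Hence that of $\cN$ is $\cA\psi$, respectively zero. By \eqref{first}, this gives the second term and shows that there are no mixed terms.

Let $T$ be TT. The metrics $\bar ge^{tT}$ have the same volume form, and \cite[Chapter 4]{Besse}
\begin{gather*}
J=\frac n2+O(t^2),\qquad \mathring A=\frac{t\,DT}{2(n-2)}+O(t^2),\\
\int R\,dv=\int R_{\bar g}\,dv-\frac{t^2}4\int\langle DT,T\rangle\,dv+O(t^3).
\end{gather*}
Since $n\kappa_n-\frac{(n+2)(n-4)}4=\frac{n(n+2)}4$, the coefficient of $t^2$ in $\cE(\bar ge^{tT})$ is
\[
-\frac{n(n+2)}{32(n-1)}\int\langle DT,T\rangle-\frac1{2(n-2)^2}\int|DT|^2=-\frac{q(T,T)}{2(n-2)^2}.\qedhere
\]
\end{proof}

Note that $\beta>n-2$. We split
\begin{equation}\label{split}
q=q_W+(\beta-n+2)\,q_R,
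\end{equation}
where $q_W$ and $q_R$ are defined like $q$, with the operators $D(D+n-2)$ and $D$ in place of $D(D+\beta)$. If $W'$ denotes the linearized Weyl tensor, then
\begin{equation}\label{qW}
q_W(S,S')=\frac{n-2}{n-3}\int_{\Sp^n}\langle W'(S),W'(S')\rangle\,dv_{\bar g}.
\end{equation}
Indeed, both sides depend only on the TT parts. The divergence of the Weyl tensor is $n-3$ times the Cotton tensor. For a TT tensor $T$, two integrations by parts therefore give
\[
\int|W'(T)|^2=2(n-3)\int\Big\langle(\nabla^*\nabla+n)\frac{DT}{2(n-2)},T\Big\rangle,
\]
which is \eqref{qW}.

\subsection{Scale-invariant perturbations}
Fix a pole of $\Sp^n$, and let $\varrho$ be a function comparable to the distance from it. Put $[S]_j=\sum_{l\le j}\varrho^l|\nabla^lS|$. Since $n\ge5$, the Hardy--Rellich inequality gives
\begin{equation}\label{hardy}
\int_{\Sp^n}\varrho^{-4}[S]_2^2\,dv_{\bar g}\le C\|S\|^2 .
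\end{equation}

\begin{lem}\label{lem:expansion}
Let $n\ge5$. There is $\delta_0>0$ with the following property. Let $g=e^{2f}\bar ge^h$ be a $C^4$ metric on $\Sp^n$ with $[f]_2+[h]_2\le\delta\le\delta_0$. Put $N=\|f\|+\|h\|$ and
\[
\nu=\sup\Big\{\int\cN(g)\psi\,dv_g:\ \psi\perp\cK,\ \|\psi\|\le1\Big\}.
\]
Then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|f^\perp\|\le C(\|h\|+\nu+\delta N)$;
\item $|d\cE_g(S)+(n-2)^{-2}q(h,S)|\le C(\nu+\delta N)\|S\|$ for all $S\in H^2$;
\item $|\cE(g)-\cE(\bar g)+\frac12(n-2)^{-2}q(h,h)|\le C(\nu^2+\delta N^2)$;
\item if $\cN(g)=0$, then $J_g\ge\frac n2$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g=\bar g+S_0$ and $S_1=2f\bar g+h$. Then $[S_0-S_1]_2\le C\delta([f]_2+[h]_2)$. The integrand of $\cE$ is smooth in $S_0$, and it is a polynomial in $\nabla S_0$ and $\nabla^2S_0$ with at most four derivatives in each term. Its third differential, measured in the norm $[\,\cdot\,]_2$, is thus bounded by $C\varrho^{-4}$. Taylor's formula and \eqref{hardy} give
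\begin{align*}
d\cE_g(S)&=d^2\cE_{\bar g}(S_1,S)+O(\delta N\|S\|),\\
\cE(g)&=\cE(\bar g)+\tfrac12d^2\cE_{\bar g}(S_1,S_1)+O(\delta N^2).
\end{align*}
Take $S=2\psi g$ with $\psi\perp\cK$, and note that $\|S-2\psi\bar g\|\le C\delta\|\psi\|$. On the orthogonal complement of $\cK$, the operator $\cA$ is an isomorphism from $H^2$ to $H^{-2}$. By \eqref{first} and Lemma \ref{lem:hessian}, the function $\pi(S_1)=f^\perp+\pi(h)$ therefore satisfies $\|\pi(S_1)\|\le C(\nu+\delta N)$. This proves (a). Inserting the same bound in the two expansions proves (b) and (c).

For (d), let $\theta=J_g-\frac n2$. Then $|\theta|\le C\delta\varrho^{-2}$, and $(-\Delta_g+\frac{n^2-4}4+\kappa_n\theta)\theta\ge0$ by \eqref{N}. For small $\delta$ the operator in parentheses is coercive, by Hardy's inequality. Testing with the negative part of $\theta$ gives $\theta\ge0$.
\end{proof}

\subsection{The Pohozaev form}
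Now take $\bar g=\bar g_\eps$, with the pole at infinity, and $\varrho=\eps/(\eps+|x|)$. Endomorphisms are matrices in the coordinates $x$, and $[S]_j$ is comparable to $\sum_{l\le j}(\eps+|x|)^l|\partial^lS|$. The vector field $Z=x\cdot\partial$ acts on matrices entry by entry. Fix a smooth function $\eta$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$, and put $\eta_\rho(x)=\eta(|x|/\rho)$. For $H\in\cP$, define $\fh\ge0$ by
\[
\fh^2=\sum_{2k<n-4}\eps^{2k}|H_k|^2+\sum_{2k=n-4}\eps^{2k}|H_k|^2\log\frac\rho\eps,
\]
where $|H_k|$ is the norm of $H_k$ in $L^2(\Sp^{n-1})$.

\begin{prop}\label{prop:coercive}
Let $5\le n\le25$. There are $R_0\ge3$ and $c,C>0$ such that, for $\rho\ge R_0\eps$ and $H\in\cP$,
\[
\|\eta_\rho H\|+\|Z(\eta_\rho H)\|\le C\fh,\qquad q\big(\eta_\rho H,Z(\eta_\rho H)\big)\ge c\,\fh^2 .
\]
\end{prop}

The proof is given in Appendix \ref{app}. It is the only place where the bound $n\le25$ is used.

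\section{A Pohozaev-type inequality}\label{sec:poho}

Let $5\le n\le25$. We consider $C^4$ metrics $g=e^{2f}\bar g_\eps e^h$ on $B_1$ such that
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $\cN(g)=0$, $f(0)=0$ and $df(0)=0$;
\item $[f]_4+[h]_4\le\delta$ on $B_{1/2}$;
\item for some $H\in\cP$, we have $\|(h-H)(\rho\,\cdot)\|_{C^{4,\gamma}(B_1)}\le\rho^s$ for all $\rho\le1$.
\end{enumerate}
Define
\[
\Phi_g(\rho)=\int_{|x|=\rho}\partial_{\mathbf n}J_g\,d\sigma_g,\qquad
b(\rho)=\sup_{\rho\le|x|\le2\rho}\sum_{l\le4}\rho^l\big(|\partial^lf|+|\partial^lh|\big),
\]
where $\mathbf n$ is the $g$-unit normal pointing out of $B_\rho$.

\begin{prop}\label{prop:poho}
There are $\delta_1,c,C>0$, depending only on $n$ and $s$, such that if \textup{(A1)--(A3)} hold with $\delta\le\delta_1$, then for $R_0\eps\le\rho\le\frac14$,
\begin{equation}\label{poho}
\Phi_g(\rho)+c\big(\|\eta_\rho f\|^2+\|\eta_\rho h\|^2\big)\le C\Big(\frac\eps\rho\Big)^{n-4}\Big(b(\rho)^2+\rho^{2s}+\frac{\eps^2}{\rho^2}\Big).
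\end{equation}
\end{prop}

\begin{proof}
Put $\tau=\eps/\rho$, $b=b(\rho)$ and $\Theta^2=\tau^{n-4}(b^2+\rho^{2s}+\tau^2)$. Let $\hat f=\eta_\rho f$ and $\hat h=\eta_\rho h$. Then $\hat g=e^{2\hat f}\bar g_\eps e^{\hat h}$ is a metric on the whole sphere, and Lemma \ref{lem:expansion} applies to it with $C\delta$ in place of $\delta$. Let $N$ and $\nu$ be the corresponding quantities.

\medskip
\textit{Step 1. The cut-off errors.} By (A3) and $2s>n-4$,
\[
\|\eta_\rho(h-H)\|^2+\|Z(\eta_\rho(h-H))\|^2\le C\eps^{n-4}\int_{B_{2\rho}}(\eps+|x|)^{2s+4-2n}dx\le C\Theta^2 .
\]
Proposition \ref{prop:coercive} and Young's inequality now give
\begin{equation}\label{hhat}
\|\hat h\|+\|Z\hat h\|\le C(\fh+\Theta),\qquad q(\hat h,Z\hat h)\ge c\,\fh^2-C\Theta^2 .
\end{equation}
The function $\cN(\hat g)$ is supported in the annulus $U=\{\rho\le|x|\le2\rho\}$. This annulus has volume $O(\tau^n)$, and on it $\varrho$ is comparable to $\tau$ and
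\begin{equation}\label{annulus}
|\cN(\hat g)|\le C\tau^{-4}b,\qquad |J_{\hat g}-\tfrac n2|+|\mathring A_{\hat g}|\le C\tau^{-2}b,\qquad |Z\hat f|\le Cb .
\end{equation}
In particular $\nu\le C\Theta$, by \eqref{hardy}.

\medskip
\textit{Step 2. The estimate of $\hat f$.} On $B_{2\eps}$, a spherical cap of fixed size, the mean value theorem turns (A1) into a linear equation $\tilde\cA f=-\cN(\bar g_\eps e^h)$. The coefficients of $\tilde\cA$ differ from those of $\cA$ by $O(\delta)$, and the leading ones are bounded in $C^1$. The right-hand side is $O(\fh+\eps^s)$, and $\eps^s\le\Theta$. Since $\cA\hat f^\parallel=0$, we obtain
\[
|\tilde\cA\hat f^\perp|\le C\big(\fh+\Theta+\delta\|\hat f^\parallel\|\big)\quad\text{on }B_{2\eps}.
\]
An element of $\cK$ is determined by its $1$-jet at $0$, and the $1$-jets of $\hat f^\parallel$ and $-\hat f^\perp$ at $0$ agree. The interior $W^{4,p}$ estimates thus yield
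\[
\|\hat f^\parallel\|\le C\|\hat f^\perp\|_{C^1(B_\eps,\bar g_\eps)}\le C\big(\|\hat f^\perp\|+\fh+\Theta+\delta\|\hat f^\parallel\|\big).
\]
Together with Lemma \ref{lem:expansion}(a) and \eqref{hhat}, this shows that for small $\delta$,
\begin{equation}\label{Nbound}
N\le C(\fh+\Theta).
\end{equation}

\medskip
\textit{Step 3. The identity.} The field $Z$ is smooth on $\Sp^n$, and $\Lie_Z\bar g_\eps=-2y\bar g_\eps$ with $y=\frac{|x|^2-\eps^2}{|x|^2+\eps^2}$. Hence
\[
\Lie_Z\hat g=2(Z\hat f-y)\hat g+S,\qquad S=e^{2\hat f}Z(e^{\hat h}),\qquad \|S-Z\hat h\|\le C\delta\|Z\hat h\| .
\]
Since $\cE$ is invariant under diffeomorphisms, $d\cE_{\hat g}(\Lie_Z\hat g)=0$. By \eqref{first} and Lemma \ref{lem:expansion}(b),
\begin{equation}\label{identity}
(n-4)\int_U\cN(\hat g)(y-Z\hat f)\,dv_{\hat g}+\frac{q(\hat h,Z\hat h)}{(n-2)^2}=O\big((\Theta+\delta N)\|Z\hat h\|\big).
\end{equation}
On $U$ we have $y=1+O(\tau^2)$. By \eqref{N} and \eqref{annulus}, the integral in \eqref{identity} equals
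\[
-\int_U\Delta_{\hat g}J_{\hat g}\,dv_{\hat g}+O\big(\tau^{n-4}(b^2+\tau^2b)\big)=\Phi_g(\rho)+O(\Theta^2).
\]
Here we used that $\hat g=g$ on $B_\rho$ and that $J_{\hat g}$ is constant outside $B_{2\rho}$. From \eqref{hhat}, \eqref{Nbound} and \eqref{identity} we get
\[
(n-4)\Phi_g(\rho)+c\,\fh^2\le C(\delta\fh^2+\fh\Theta+\Theta^2).
\]
For small $\delta$ it follows that $\Phi_g(\rho)+c'\fh^2\le C\Theta^2$. With \eqref{Nbound}, this proves \eqref{poho}.
\end{proof}

We next let $\eps$ tend to zero. Observe that $(2\eps)^{-2}\bar g_\eps\to|x|^{-4}|dx|^2$.

\begin{prop}\label{prop:limit}
Let $g_i=e^{2f_i}\bar g_{\eps_i}e^{h_i}$ satisfy \textup{(A1)--(A3)} with $\delta=\delta_1$ and polynomials $H^{(i)}$, and let $J_{g_i}>0$. Suppose that $\eps_i\to0$, $H^{(i)}\to H$, $h_i\to h$ in $C^4(B_1)$, and $f_i\to f$ in $C^4_{\rm loc}(B_1\setminus\{0\})$. Then $f(x)\to0$ as $x\to0$, and the scalar curvature of
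\[
g_\infty=\lim_{i\to\infty}(2\eps_i)^{-2}g_i=|x|^{-4}e^{2f}e^h
\]
vanishes at some point of $B_1\setminus\{0\}$.
\end{prop}

\begin{proof}
The metric $(2\eps_i)^{-2}g_i$ satisfies $Q=(n^2-4)\eps_i^2J$. Hence $Q_{g_\infty}=0$ and $J:=J_{g_\infty}\ge0$.

By (A2), $|\Phi_{g_i}(\frac14)|\le C\eps_i^{n-4}$. We apply \eqref{poho} with $\rho=\frac14$, then \eqref{hardy} and Fatou's lemma, and obtain
\begin{equation}\label{L2}
\int_{B_{1/4}}\big(f^2+|h|^2\big)|x|^{4-2n}\,dx<\infty .
\end{equation}
Since $h-H=O(|x|^s)$, the function $|H|^2|x|^{4-2n}$ is integrable near $0$ as well. As $\deg H\le\frac{n-4}2$, this forces $H=0$. Thus $\|h(\rho\,\cdot)\|_{C^{4,\gamma}(B_1)}\le\rho^s$.

The function $u=|x|^{4-n}e^{\frac{n-4}2f}$ solves $P_{e^h}u=0$, and $|x|^{4-n}$ is biharmonic. The Schauder estimates for $u-|x|^{4-n}$ on annuli, together with \eqref{L2}, give
\begin{equation}\label{decay}
b(\rho)\le C\Big(\rho^{-n}\int_{B_{4\rho}\setminus B_{\rho/2}}f^2\,dx\Big)^{1/2}+C\rho^s=o\big(\rho^{\frac{n-4}2}\big)\qquad\text{as }\rho\to0,
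\end{equation}
where $b$ now refers to the limit $(f,h)$. In particular $f(x)\to0$. Next we divide \eqref{poho} by $(2\eps_i)^{n-4}$ and let $i\to\infty$ with $\rho$ fixed. This yields
\begin{equation}\label{flux}
\Phi_{g_\infty}(\rho)\le C\rho^{4-n}\big(b(\rho)^2+\rho^{2s}\big)=o(1)\qquad\text{as }\rho\to0 .
\end{equation}

Let $z=x/|x|^2$ and $r=|z|$. By \eqref{decay}, $\partial_z^l(g_\infty-|dz|^2)=o(r^{-\frac{n-4}2-l})$ for $l\le4$. If $\bar J(r)$ is the Euclidean mean of $J$ over $\{|z|=r\}$, it follows that
\[
\Phi_{g_\infty}(1/r)=-|\Sp^{n-1}|\,r^{n-1}\bar J'(r)+o(1).
\]
Since $\bar J(r)\to0$, integrating \eqref{flux} from $r$ to $\infty$ gives $\bar J(r)=o(r^{2-n})$.

Suppose that $J>0$ everywhere. By \eqref{Q}, $J$ is a supersolution of $-\Delta_{g_\infty}+\frac n2J$. Since $\frac{n-4}2>\frac14$, the function $r^{2-n}(1+r^{-1/4})$ is a subsolution for large $r$. The maximum principle gives $J\ge cr^{2-n}$ for large $r$, a contradiction.
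\end{proof}

\section{Proof of Theorem \ref{thm:compact}}\label{sec:compact}

We first prove the upper bound. Suppose that $u_i\in\cM(g_0)$ and $u_i(p_i)=\max_Mu_i\to\infty$. Put $g_i=g_{u_i}$ and $\lambda_i=2u_i(p_i)^{-\frac2{n-4}}$. We pass to subsequences without comment.

\medskip
\textit{Step 1. The highest bubble.} In the coordinates \eqref{coord} at $p_i$, write $g_i=e^{2f_i}\bar g_{\lambda_i}e^{h_i}$. Then $f_i(0)=0$ and $df_i(0)=0$. By Lemma \ref{lem:harnack}, the functions $\lambda_i^{(n-4)/2}u_i(\lambda_i\,\cdot)$ converge in $C^4_{\rm loc}(\R^n)$ to a positive entire solution. The limit attains its maximum $2^{(n-4)/2}$ at $0$, and it is not constant by \eqref{Jlower}. By Theorem \ref{thm:Lu} it equals $w_{0,1}^{(n-4)/2}$. Thus $f_i(\lambda_i\,\cdot)\to0$ locally uniformly.

Fix small numbers $\delta',r_0>0$. Let $r_i$ be the largest $r\le r_0$ such that $|f_i|\le\delta'$ on $B_r$. Then $\eps_i:=\lambda_i/r_i\to0$. We dilate the coordinates so that $B_{r_i}$ becomes $B_1$, and keep the names $f_i$ and $h_i$. Now $g_i=e^{2f_i}\bar g_{\eps_i}e^{h_i}$ on $B_2$, and
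\begin{equation}\label{maximal}
|f_i|\le\delta'\ \text{ on }B_1,\qquad \max_{|x|=1}|f_i|=\delta'\ \text{ if }r_i<r_0 .
\end{equation}
For $x\in B_{1/2}$, apply Lemma \ref{lem:harnack} to the ball of radius $(\eps_i+|x|)/4$ about $x$, after rescaling. It gives a scale-invariant $C^{4,\gamma}$ bound for $f_i$. By interpolation, $[f_i]_4\le\delta_1/2$ on $B_{1/2}$ if $\delta'$ is small. If $r_0$ is small, then $[h_i]_4\le\delta_1/2$, and (A3) follows from \eqref{taylor}. Hence (A1)--(A3) hold with $\delta=\delta_1$.

\medskip
\textit{Step 2. The global limit.} Let $\tilde g_i=r_i^{-2}g_0$. The pointed manifolds $(M,\tilde g_i,p_i)$ converge to a limit $(X,\tilde g,o)$. It is $M$ with a multiple of $g_0$ if $\lim r_i>0$, and Euclidean space if $r_i\to0$. Write
\[
g_i=w_i^2\tilde g_i,\qquad v_i=\Big(\frac{w_i}{2\eps_i}\Big)^{\frac{n-2}2},
\]
so that $(2\eps_i)^{-2}g_i=v_i^{4/(n-2)}\tilde g_i$. The choice of $p_i$ and \eqref{Jlower} give
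\begin{equation}\label{super}
w_i\le\frac2{\eps_i},\qquad L_{\tilde g_i}v_i\ge\frac{n(n-2)}4w_i^2v_i\qquad\text{on }M .
\end{equation}
On $B_1$, the function $v_i$ is comparable to $(\eps_i+|x|)^{2-n}$. By the weak Harnack inequality, $v_i$ is bounded in $L^p_{\rm loc}(X)$ for $1<p<\frac n{n-2}$. Hence $v_i\rightharpoonup v$, and the positive measures $\mu_i=L_{\tilde g_i}v_i\,dv_{\tilde g_i}$ converge to the Radon measure $\mu=L_{\tilde g}v$.

We claim that there is $c_0>0$ such that the functions $w_i$ are uniformly bounded near every point $x$ with $\mu(\{x\})<c_0$. Indeed, suppose that $x_i\to x$ and $w_i(x_i)\to\infty$. Let $\sigma_i=w_i(x_i)^{-1/2}$, let $z_i$ maximize $(\sigma_i-\operatorname{dist}(\cdot,x_i))w_i$, and put $a_i=1/w_i(z_i)$. Then $z_i\to x$ and $a_i\to0$. For each fixed $R$ and large $i$, we have $w_i\le2/a_i$ on $B(z_i,Ra_i)$. Lemma \ref{lem:harnack} gives $w_i\ge c/a_i$ on $B(z_i,a_i)$. The two inequalities in \eqref{super} then imply
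\[
\mu_i\big(B(z_i,a_i)\big)\ge c\,(a_i/\eps_i)^{\frac{n-2}2}\ge c_0 .
\]
Thus $\mu(\{x\})\ge c_0$, and the claim follows.

The set $\Sigma=\{x:\mu(\{x\})\ge c_0\}$ is locally finite and contains $o$, and $X\setminus\Sigma$ is connected. Wherever $w_i$ is locally bounded, Lemma \ref{lem:harnack} gives a Harnack inequality and $C^{4,\gamma}$ bounds for $v_i$. Hence $\Sigma\cap B_1=\{o\}$, and $v_i\to v>0$ in $C^4_{\rm loc}(X\setminus\Sigma)$. The metric $g_\infty=v^{4/(n-2)}\tilde g$ has $Q=0$ and $J\ge0$, so
\[
-\Delta J+\frac n2J^2=2|A|^2\qquad\text{on }X\setminus\Sigma .
\]
By Proposition \ref{prop:limit}, $J$ vanishes somewhere. The strong maximum principle gives $J\equiv0$, and then $A\equiv0$. Thus $g_\infty$ is Ricci-flat, and $\mu$ is supported in $\Sigma$.

\medskip
\textit{Step 3. The case $r_i\to0$.} Write $g_\infty=\phi^{-2}|dx|^2$. Since $g_\infty$ is Einstein, the Hessian of $\phi$ is pure trace. Hence $\phi=a|x|^2+\langle e,x\rangle+c$ on the connected set $\R^n\setminus\Sigma$, with constants $a,c\in\R$ and $e\in\R^n$. Near $0$ we have $\phi=|x|^2e^{-f}$, and $f(x)\to0$ by Proposition \ref{prop:limit}. So $\phi=|x|^2$. It follows that $v=|x|^{2-n}$ and $\Sigma=\{0\}$. Consequently $f_i\to0$ uniformly on $\{|x|=1\}$, which contradicts \eqref{maximal}.

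\medskip
\textit{Step 4. The case $\lim r_i>0$.} Now $X=M$, the set $\Sigma$ is finite, and $L_{\tilde g}v$ is a positive combination of the Dirac masses at its points. Near $x\in\Sigma$ we therefore have $v=(c_x+o(1))\operatorname{dist}(x,\cdot)^{2-n}$ with $c_x>0$. In inverted coordinates about $x$, the metric $g_\infty$ is $C^0$-asymptotic to a Euclidean metric. Thus $(M\setminus\Sigma,g_\infty)$ is complete and Ricci-flat, and its asymptotic volume ratio is the number of points of $\Sigma$. By the Bishop--Gromov theorem, $\Sigma$ is one point and $(M\setminus\Sigma,g_\infty)$ is Euclidean space. So $M$ is simply connected and the Weyl tensor of $g_0$ vanishes. By Kuiper's theorem $(M,g_0)$ is conformally equivalent to the round sphere, contrary to our assumption.

\medskip
\textit{Step 5. Conclusion.} We have shown that $\cM(g_0)$ is bounded in $L^\infty$. By Lemma \ref{lem:harnack}, $\|u\|_{C^{4,\gamma}(M)}\le C\min_Mu$ for all $u\in\cM(g_0)$. Suppose that $\min u_i\to0$ along a sequence in $\cM(g_0)$. By \eqref{eq2}, the functions $u_i/\min u_i$ converge to some $\tilde u\ge1$ with $P_{g_0}\tilde u=0$. But $P_{g_0}u_1>0$, so
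\[
0<\int_M\tilde uP_{g_0}u_1\,dv_{g_0}=\int_Mu_1P_{g_0}\tilde u\,dv_{g_0}=0 .
\]
This contradiction proves the lower bound. Finally, by \eqref{Jlower}, $C^4$ limits of elements of $\cM(g_0)$ have positive scalar curvature. Hence $\cM(g_0)$ is compact.\qed

\section{Proof of Theorem \ref{thm:blowup}}\label{sec:blowup}

\subsection{The metric}
Let $n\ge13$. Fix a smooth trace-free symmetric matrix field $K$, supported in $B_1$, with $W'(K)\not\equiv0$. For a large integer $j_0$, put
\[
x_j=2^{-j}e_1,\qquad \lambda_j=4^{-j},\qquad a_j=\lambda_j^{\frac{n-4}2},\qquad
h(x)=\sum_{j\ge j_0}a_jK\Big(\frac{x-x_j}{\lambda_j}\Big),
\]
and let $g_0=\bar g_1e^h$. The summands have disjoint supports, their $C^m$ norms tend to zero, and their $m$-th derivatives all have the same $C^{0,\alpha}$ seminorm. Hence $g_0\in C^{m,\alpha}$, and $g_0$ is smooth away from $0$. The Weyl tensor of $e^{aK}$ is $aW'(K)+O(a^2)$, which proves (i).

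For $p=(\xi,\lambda)\in\R^n\times(0,\infty)$, let $q_p$, $\cK_p$ and $\cA_p$ be the objects of Section \ref{sec:energy} for the round metric $\bar g_p$. Since $q_W\le q\le\frac\beta{n-2}q_W$, formula \eqref{qW} shows that $q_p(K,K)$ is comparable to the Euclidean integral
\[
\int_{B_1}|W'(K)|^2w_p^{n-4}\,dx .
\]
So $q_p(K,K)$ is positive, and it tends to zero as $p$ leaves every compact set. Choose a compact domain $\Omega\subset\R^n\times(0,\infty)$ with
\begin{equation}\label{Omega}
\max_{p\in\Omega}q_p(K,K)>\max_{p\in\partial\Omega}q_p(K,K).
\end{equation}
The constants below may depend on $K$ and $\Omega$, but not on $j$ or $j_0$. Put $\delta=2^{-j_0}$.

\subsection{A Lyapunov--Schmidt reduction}
Fix $j\ge j_0$, and use $(x-x_j)/\lambda_j$ as the coordinate. In this coordinate, consider the round metrics $\bar g_p$ with $p\in\Omega$. They are uniformly equivalent in every $C^l$, and $g_0$ is conformal to $\bar g_pe^h$. We have $h=a_jK+h'$, where $h'$ is the sum of the other terms.

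Let $\varrho$ be the distance from $\infty$ in one of these metrics, and let $\varrho_j=\lambda_j+\varrho$. For $z\in\Sp^n$, let $B_z$ be the ball of radius $\varrho_j(z)/2$ about $z$, with the metric rescaled by $\varrho_j(z)^{-2}$. Define
\[
\|f\|_\star=\sup_z\frac{\varrho_j(z)}{\lambda_j}\|f\|_{C^{4,1/2}(B_z)},\qquad
\|\zeta\|_{\star\star}=\sup_z\frac{\varrho_j(z)^5}{\lambda_j}\|\zeta\|_{C^{0,1/2}(B_z)} .
\]
For $i\ne j$, put $d_i=|x_i-x_j|$, so that $\frac12\max\{2^{-i},2^{-j}\}\le d_i\le\delta$. On the sphere, the $i$-th term of $h$ is supported in a ball of radius comparable to $\sigma_i=\lambda_i\lambda_j/d_i^2$, on which $\varrho_j$ is comparable to $\lambda_j/d_i$. Its $l$-th derivatives are $O(a_i\sigma_i^{-l})$. Since $\frac{n-4}2\ge\frac92$, its $\star$-norm is at most
\[
Cd_i^{-1}a_i(d_i/\lambda_i)^{9/2}\le C\delta .
\]
The square of its $H^2$ norm is at most
\[
Ca_i^2\sigma_i^{n-4}=Ca_j^2(\lambda_i/d_i)^{2(n-4)}\le C4^{-i}a_j^2 .
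\]
Also $\|a_jK\|_\star\le Ca_j/\lambda_j\le C\delta$. We conclude that
\begin{equation}\label{hsmall}
\|h\|_\star\le C\delta,\qquad \|h'\|\le C\delta a_j .
\end{equation}

\begin{lem}\label{lem:LS}
If $j_0$ is large, then for each $p\in\Omega$ there is $f_p\in C^{4,1/2}(\Sp^n)$, of class $C^1$ in $p$, such that
\[
\|f_p\|_\star\le C\delta,\qquad f_p\perp\cK_p,\qquad e^{nf_p}\cN(e^{2f_p}\bar g_pe^h)\in\cK_p .
\]
\end{lem}

\begin{proof}
Let $G_p$ be the inverse of $\cA_p$ on $\cK_p^\perp$, extended by zero on $\cK_p$. Its kernel is $O(\operatorname{dist}^{4-n})$, and
\[
\int_{\Sp^n}\operatorname{dist}(z,z')^{4-n}\varrho_j(z')^{-5}\,dv(z')\le C\varrho_j(z)^{-1}.
\]
The projection of $\zeta$ to $\cK_p$ has size $O(\lambda_j\|\zeta\|_{\star\star})$. The Schauder estimates on the balls $B_z$ therefore give $\|G_p\zeta\|_\star\le C\|\zeta\|_{\star\star}$.

Let $F_p(f)=e^{nf}\cN(e^{2f}\bar g_pe^h)$. Each term of this expression contains at most four derivatives, and $\lambda_j/\varrho_j\le1$. Hence, for $\|f\|_\star\le1$,
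\[
\|F_p(0)\|_{\star\star}\le C\|h\|_\star,\qquad
\|(dF_p(f)-\cA_p)\psi\|_{\star\star}\le C(\|f\|_\star+\|h\|_\star)\|\psi\|_\star .
\]
By \eqref{hsmall}, the map $f\mapsto-G_p(F_p(f)-\cA_pf)$ is a contraction of a ball of radius $C\delta$. Its fixed point has the three stated properties. The map depends smoothly on $p$, and so does the fixed point.
\end{proof}

\subsection{The reduced energy}
Let $g(p)=e^{2f_p}\bar g_pe^h$ and $\mathcal F(p)=\cE(g(p))$. Since $dv_{g(p)}=e^{nf_p}dv_{\bar g_p}$, Lemma \ref{lem:expansion} applies with $\nu=0$. Part (a) gives $\|f_p\|\le C\|h\|\le Ca_j$. Part (c) and \eqref{hsmall} then give
\[
\mathcal F(p)=\cE(\bar g)-a_j^2\Big(\frac{q_p(K,K)}{2(n-2)^2}+O(\delta)\Big).
\]
Fix $j_0$ large. By \eqref{Omega}, $\mathcal F$ attains its minimum over $\Omega$ at an interior point $p_j$, and
\begin{equation}\label{level}
\cE(\bar g)-Ca_j^2\le\mathcal F(p_j)<\cE(\bar g).
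\end{equation}

Let $\zeta=F_{p_j}(f_{p_j})\in\cK_{p_j}$. The $n+1$ derivatives of $\log w_p$ with respect to $p$ form a basis of $\cK_p$. So there is a directional derivative $\partial$ at $p_j$ with $\partial\log w_p=\zeta$. Differentiating the relation $f_p\perp\cK_p$ and using $|f_p|\le C\delta$, we find $|\int\zeta\,\partial f_p|\le C\delta\int\zeta^2$. By \eqref{first},
\[
0=\partial\mathcal F=(n-4)\int\zeta(\zeta+\partial f_p)\,dv_{\bar g_{p_j}}\ge(n-4)(1-C\delta)\int\zeta^2\,dv_{\bar g_{p_j}} .
\]
Thus $\zeta=0$, that is, $\cN(g(p_j))=0$. By Lemma \ref{lem:expansion}(d), $g(p_j)$ has positive scalar curvature. Hence $g(p_j)=g_{u_j}$ for some $u_j\in\cM(g_0)$. The value $u_j(x_j)$ is comparable to $\lambda_j^{-(n-4)/2}$, which proves (iii).

If $\cN(g)=0$, then $\int Q_g=\frac{n^2-4}4\int J_g$ and $\cE(g)=\frac{n+2}2\int J_g$. For solutions we therefore have $\mathcal I_{4,2}=c(n)\,\cE^{2/(n-2)}$ with $c(n)>0$. Now (ii) follows from \eqref{level}.\qed

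\appendix
\section{Positivity of the Pohozaev form}\label{app}

We prove Proposition \ref{prop:coercive}. We may assume that $8\le n\le25$ and, by scaling, that $\eps=1$. Put $a=n-4$ and $t=\log|x|$, and let $g_\theta$ be the standard metric of $\Sp^{n-1}$. Then
\[
\bar g=\cosh^{-2}t\,(dt^2+g_\theta),\qquad y=\tanh t,\qquad Z=\partial_t=\nabla y .
\]
If $\deg H<\frac a2$, then $H$ and $ZH$ belong to $H^2(\Sp^n)$. The main step is the following statement.

\begin{prop}\label{prop:algebra}
If $0\ne H\in\cP$ and $\deg H<\frac a2$, then $q(H,ZH)>0$.
\end{prop}

\subsection{Exponential polynomials}
For integers $k_0\le k_1$ of the same parity, let $V(k_0,k_1)$ be the span of the functions $e^{kt}$ with $k=k_0,k_0+2,\dots,k_1$. For $b>2k_1$ and $\varphi\in V(k_0,k_1)$, set
\[
I_b(\varphi)=\int_\R\varphi^2\tanh t\,\cosh^{-b}t\,dt .
\]

\begin{lem}\label{lem:jacobi}
Let $b>2k_1$. The form $I_b$ is positive definite on $V(k_0,k_1)$ in each of the following cases:
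\begin{enumerate}[label=\textup{(\roman*)}]
\item $k_0\ge3$, $k_1\le10$ and $b\le23$;
\item $k_0=2$, $k_1\le8$ and $b\le19$.
\end{enumerate}
\end{lem}

\begin{proof}
The hypotheses persist when $k_1$ is lowered. By Sylvester's criterion, it suffices to show that the determinant of $I_b$ is positive. Let $j\le4$ be the dimension of $V(k_0,k_1)$, and let $\sigma=k_0+k_1$. In the variable $y$, the form becomes
\[
\int_{-1}^1y\,P(y)^2(1-y)^{\frac b2-1-k_1}(1+y)^{\frac b2-1+k_0}\,dy,\qquad\deg P<j .
\]
Its eigenvalues relative to this Jacobi weight are the zeros of the corresponding Jacobi polynomial $P_j$. So the determinant has the sign of $(-1)^jP_j(0)$. By the explicit formula for $P_j$ \cite[(4.3.2)]{Szego}, the number $(-2)^jP_j(0)$ is the coefficient of $z^j$ in $(1+z)^{\frac{b+\sigma}2}(1-z)^{\frac{b-\sigma}2}$. For $j=1,2,3,4$, this coefficient multiplied by $j!$ is
\[
\sigma,\qquad \sigma^2-b,\qquad \sigma(\sigma^2-3b+2),\qquad \sigma^2(\sigma^2-6b+8)+3b(b-2).
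\]
In case (i) we have $\sigma\ge2j+4$. Positivity follows from $64>23$, $100>67$ and $144>130$. In case (ii) we have $\sigma=2j+2$, and the four numbers are $4$, $36-b$, $8(66-3b)$ and $3b^2-606b+10800$. They are positive for $b\le19$.
\end{proof}

\subsection{Decomposition into angular types}\label{sec:types}
The conditions defining $\cP$ say that $H=\sum e^{kt}E_k$, where each $E_k$ is a trace-free symmetric endomorphism of $T\Sp^{n-1}$. Under $O(n)$, such fields split into pairwise inequivalent irreducible modules of three types (see \cite{RO} and \cite{GKW3}):
\begin{itemize}
\item \emph{tensor type:} $E$ is TT and $(\nabla^*\nabla+2)E=\mu E$, where $\mu=\ell(\ell+n-2)$, $\ell\ge2$;
\item \emph{vector type:} $E=\Lie_Vg_\theta$ with $\operatorname{div}V=0$; here we put $\mu=0$;
\item \emph{scalar type:} $E$ is the trace-free Hessian of a spherical harmonic $Y$ of degree $\ell\ge2$; here $\mu=\ell(\ell+n-2)$.
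\end{itemize}
The forms $q_W$ and $q_R$ and the operator $Z$ are $O(n)$-invariant. By Schur's lemma, it suffices to prove Proposition \ref{prop:algebra} for $H=\varphi(t)E$, with $E$ in one irreducible module. The action of $-\mathrm{Id}$ shows that $\varphi\in V(k_0,k_1)$ for some $k_0\ge2$, and $k_1<\frac a2$ gives $k_1\le10$.

A quadratic element of $\cP$ has the form $W_{ipjq}x_px_q$ for an algebraic Weyl tensor $W$. It is of tensor type with $\ell=2$. In all other cases, therefore, $k_0\ge3$. For the scalar type we even have $k_0\ge\ell+2$ and $k_0\equiv\ell\pmod2$. Indeed, the Euclidean double divergence of $|x|^kE$ is a nonzero multiple of $|x|^{k-2}Y$, and it must be a polynomial.

By \eqref{qW} and the conformal invariance of the Weyl tensor,
\begin{equation}\label{Wpos}
q_W(H,ZH)=\frac{n-2}{n-3}\cdot\frac a2\int_{\Sp^{n-1}}\int_\R|W'(H)|^2\tanh t\,\cosh^{-a}t\,dt\,d\theta,
\end{equation}
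where $W'$ and the norm are those of the cylinder $dt^2+g_\theta$. For each $\theta$, the components of $W'(H)$ belong to $V(k_0,k_1)$. So \eqref{Wpos} is nonnegative whenever $I_a$ is positive on this space. We next compute $q_R(H,ZH)$.

\medskip
\textit{Tensor and vector types.} Normalize $\int|E|^2d\theta=1$. These modules do not occur in spaces of functions, so $\pi(H)=0$. For compactly supported $\varphi$, the coefficient of $\tau^2$ in the total scalar curvature of $\bar ge^{\tau H}$ is thus $-\frac14q_R(H,H)$. On the other hand, if the metrics $g_t$ on $\Sp^{n-1}$ have a fixed volume form, then $dt^2+g_t$ has scalar curvature $R_{g_t}-\frac14|\partial_tg_t|^2$. The coefficient of $\tau^2$ in the total scalar curvature of $g_\theta e^{\tau E}$ is $-\frac\mu4$. The conformal transformation law now gives
\begin{equation}\label{qR}
q_R(\varphi E,\varphi E)=\int_\R(\varphi'^2+\mu\varphi^2)\cosh^{2-n}t\,dt .
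\end{equation}
By density, this holds whenever $\varphi E\in H^1(\Sp^n)$. Polarizing and integrating by parts, we get
\begin{equation}\label{TVpos}
q_R(H,ZH)=\frac{n-2}2\big(I_{a+2}(\varphi')+\mu I_{a+2}(\varphi)\big).
\end{equation}

\medskip
\textit{Scalar type.} Normalize $\int Y^2d\theta=1$. For a function $\chi(t)$, let $S_\chi$ be the endomorphism corresponding to $\chi Y\,dt^2$ on the cylinder. With $X=\frac12(\varphi\nabla_\theta Y-\varphi'Y\partial_t)$, we have on the cylinder
\[
H=\Lie_X(dt^2+g_\theta)+\frac{\mu\varphi Y}{n-1}(dt^2+g_\theta)+\chi Y\,dt^2,\qquad \chi=\varphi''-\frac{\mu}{n-1}\varphi .
\]
So $H$ and $ZH$ have the same TT parts as $S_\chi$ and $S_{\chi'}$. Since $\frac\mu{n-1}\le\ell^2$, we have $0\ne\chi\in V(\ell+2,k_1)$. The curvature tensor of a metric $F^2dt^2+g_\theta$ differs from that of the cylinder only in the components containing $\partial_t$ twice, which are given by $-F^{-1}\nabla_\theta^2F$. Hence $|W'(S_\chi)|^2$ is a positive constant times $\chi^2|E|^2$, and
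\begin{equation}\label{Wchi}
q_W(S_\chi,S_{\tilde\chi})=c\int_\R\chi\tilde\chi\cosh^{-a}t\,dt,\qquad c=c(n,\ell)>0 .
\end{equation}

On functions $G(t)Y$, the operator $-\Delta_{\bar g}$ acts as
\[
\Lambda=\cosh^2t\,\big(-\partial_t^2+(n-2)\tanh t\,\partial_t+\mu\big).
\]
Since $\nabla Z=-y\,\mathrm{Id}$, every TT tensor $T$ on $\Sp^n$ satisfies $-\Delta(T(Z,Z))=(DT)(Z,Z)$. By equivariance, the $L^2$ function $(DH^\TT)(Z,Z)$ has the form $G(t)Y$. For test functions $\tilde\chi$, it follows that
\[
q_R(H,S_{\tilde\chi})=\int_\R G\tilde\chi\cosh^{2-n}t\,dt,\qquad
q_W(H,S_{\tilde\chi})=\int_\R\big((\Lambda+n-2)G\big)\tilde\chi\cosh^{2-n}t\,dt .
\]
The first formula extends to $\tilde\chi=\chi'$. Comparing the second with \eqref{Wchi}, we obtain
\[
(\Lambda+n-2)G=c\,\chi\cosh^2t .
\]

This equation can be solved explicitly. Put
\[
\mu'=\mu+n-3=(\ell+1)(\ell+1+a),\qquad \mathsf L=-\partial_t^2+a\tanh t\,\partial_t+\mu' .
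\]
Direct computations give $(\Lambda+n-2)(\psi\cosh t)=\cosh^3t\,\mathsf L\psi$ and
\[
2\cosh t\,\mathsf Le^{jt}=(\mu'-j^2+aj)e^{(j+1)t}+(\mu'-j^2-aj)e^{(j-1)t}.
\]
The first coefficient is positive for $0<j<a$, and the second vanishes for $j=\ell+1$. So there is a nonzero $\psi\in V(\ell+1,k_1-1)$ with $\chi=\cosh t\,\mathsf L\psi$. The function $(G-c\,\psi\cosh t)Y$ lies in $L^2(\Sp^n)$ and is annihilated by $-\Delta+n-2$ away from the two poles. Points are removable for $L^2$ solutions when $n\ge4$. Hence $G=c\,\psi\cosh t$, and
\[
q_R(H,ZH)=c\int_\R\psi\chi'\cosh^{-a-1}t\,dt=c\int_\R\big((a+1)\psi\tanh t-\psi'\big)\,\mathsf L\psi\,\cosh^{-a}t\,dt .
\]
Integration by parts gives
\begin{align*}
\int_\R\psi'\,\mathsf L\psi\,\cosh^{-a}t\,dt&=\frac a2\big(I_a(\psi')+\mu'I_a(\psi)\big),\\
\int_\R\psi\tanh t\,\mathsf L\psi\,\cosh^{-a}t\,dt&=I_a(\psi')+\mu'I_a(\psi)+\frac{a+2}2I_{a+2}(\psi).
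\end{align*}
We arrive at
\begin{equation}\label{Spos}
q_R(H,ZH)=\frac{c(n-2)}2\big(I_a(\psi')+\mu'I_a(\psi)+(a+1)I_{a+2}(\psi)\big).
\end{equation}

\medskip
We now combine \eqref{split}, \eqref{Wpos}, \eqref{TVpos} and \eqref{Spos}. Since $a+2\le23$, Lemma \ref{lem:jacobi}(i) proves $q(H,ZH)>0$ for all modules except the tensor type with $\ell=2$. If $n\le21$, then $a+2\le19$ and $k_1\le8$, so Lemma \ref{lem:jacobi}(ii) covers this module as well.

\subsection{The tensor type with \texorpdfstring{$\ell=2$ and $22\le n\le25$}{l=2 and 22<=n<=25}}
Here $\mu=2n$ and $\varphi=\sum c_ke^{kt}$. The exponents are $2,4,6,8$ if $n\le24$, and $2,4,6,8,10$ if $n=25$. The tensor $H=\varphi E$ is TT on $\Sp^n$, and $DH=(\Lambda\varphi)E$ by \eqref{qR}. Therefore
\[
q(\varphi E,\tilde\varphi E)=\int_\R\Lambda\varphi\,\Lambda\tilde\varphi\,\cosh^{-n}t\,dt+\beta\int_\R(\varphi'\tilde\varphi'+2n\varphi\tilde\varphi)\cosh^{2-n}t\,dt .
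\]
Let $M_\sigma=\int_\R e^{\sigma t}\cosh^{-a}t\,dt$. Inserting the factor $\tanh t$, respectively $\cosh^{-2}t$, multiplies this integral by $\frac\sigma a$, respectively $\frac{a^2-\sigma^2}{a(a+1)}$. Moreover,
\[
M_{\sigma+2}=\frac{a+\sigma}{a-\sigma-2}\,M_\sigma .
\]
With $\sigma=k+l$, we obtain $q(e^{kt}E,e^{lt}E)=M_\sigma B_{kl}$, where
\[
B_{kl}=(kl+2n)^2+\frac{4n\sigma^2}a+\frac{(n-2)kl\big(\sigma^2+a(n-2)\big)+\beta(kl+2n)(a^2-\sigma^2)}{a(a+1)} .
\]
Thus $q(H,ZH)=\frac12M_4\sum m_{kl}c_kc_l$, with the rational symmetric matrix
\[
m_{kl}=(k+l)\frac{M_{k+l}}{M_4}B_{kl}.
\]
Gaussian elimination, in the order $k=2,4,\dots$, gives the following pivots, shown to three significant digits.
\[
\begin{array}{c|ccccc}
n&k=2&k=4&k=6&k=8&k=10\\\hline
22&1.19\cdot10^5&2.06\cdot10^5&2.64\cdot10^6&8.01\cdot10^8&\\
23&1.41\cdot10^5&2.06\cdot10^5&1.86\cdot10^6&2.44\cdot10^8&\\
24&1.68\cdot10^5&2.06\cdot10^5&1.34\cdot10^6&8.44\cdot10^7&\\
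25&1.97\cdot10^5&2.07\cdot10^5&9.72\cdot10^5&2.33\cdot10^7&6.50\cdot10^{10}
\end{array}
\]
All pivots are positive, so the four matrices are positive definite. This completes the proof of Proposition \ref{prop:algebra}.\qed

\begin{rmk}
We record the data for $n=25$. The ratios $M_\sigma/M_4$ for $\sigma=4,6,\dots,20$ are
\[
1,\ \ \tfrac53,\ \ \tfrac{45}{13},\ \ \tfrac{1305}{143},\ \ \tfrac{4495}{143},\ \ \tfrac{13485}{91},\ \ \tfrac{13485}{13},\ \ \tfrac{166315}{13},\ \ 498945,
\]
and the upper triangle of $(B_{kl})$ is, to two decimals,
\[
\begin{pmatrix}
49283.79&51021.24&51521.17&50595.15&48054.73\\
&55177.30&57438.08&57426.68&54766.23\\
&&60614.66&60485.61&56485.57\\
&&&59018.16&52270.56\\
&&&&41178.96
\end{pmatrix}.
\]
There is an independent check. For the coefficients $(c_k)=(\tau,-8126,1662,-98,1)$, our matrix gives $\min_\tau\sum m_{kl}c_kc_l/m_{22}\approx3.305\cdot10^5$. The same number results from the expression $-\Delta_n/(4A_n^2)$ at $n=25$, where $A_n$ and $\Delta_n$ are the polynomials computed in \cite[Appendix A.2]{LWW}.
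\end{rmk}

\subsection{The critical degree and the proof of Proposition \ref{prop:coercive}}
Write $H=H'+H''$, where $\deg H'<\frac a2$ and $H''$ is homogeneous of degree $\frac a2$. Thus $H''=0$ if $n$ is odd. The upper bound in Proposition \ref{prop:coercive} follows by direct integration. As $\rho\to\infty$, we have $\eta_\rho H'\to H'$ and $Z(\eta_\rho H')\to ZH'$ in $H^2$. Since $\cP$ is finite-dimensional, Proposition \ref{prop:algebra} gives
\[
q\big(\eta_\rho H',Z(\eta_\rho H')\big)\ge c|H'|^2\qquad\text{for large }\rho .
\]

The tensors $\eta_\rho H''$ and $Z(\eta_\rho H'')$ are bounded in $H^1$, and $q_R$ is bounded on $H^1$. In the integral \eqref{qW}, the mixed terms between $H'$ and $H''$ converge, and the annulus $\{\rho\le|x|\le2\rho\}$ contributes a bounded amount. Hence
\[
q\big(\eta_\rho H,Z(\eta_\rho H)\big)\ge c|H'|^2+c\log\rho\int_{\Sp^{n-1}}|W'(H'')|^2d\theta-C|H''|\big(|H'|+|H''|\big).
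\]
If $W'$ is injective on the homogeneous elements of $\cP$ of degree $\frac a2$, then the right-hand side is at least $c'\fh^2$ for large $\rho$, as required.

The kernel of $W'$ is $O(n)$-invariant, so it suffices to consider $H''=e^{at/2}E$ with $E\ne0$ in one irreducible module. For the scalar type, the function $\chi$ of Section \ref{sec:types} is nonzero, and so $W'(H'')\ne0$. For the other two types, suppose that $W'(H'')=0$. Since $H''\in H^1\cap W^{2,1}(\Sp^n)$, formula \eqref{qW} shows that $D(D+n-2)(H'')^\TT=0$ in the sense of distributions. Then $(H'')^\TT=0$, which contradicts \eqref{qR}. The proof is complete.\qed

\end{document}
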